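\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\Alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lat}{L}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
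\DeclareMathOperator{\cha}{char}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{N}

\begin{document}

\title[Rokhlin property for linear sofic groups]{Rokhlin property and optimal rank amplification for linear sofic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Rokhlin lemma for linear sofic groups over an arbitrary field. Every countable linear sofic group embeds into the unit group of a rank ultraproduct $R$ in such a way that, for each non-empty finite subset $F$ of the group, $R$ is the direct sum of the $F$-translates of one principal right ideal. No amenability is assumed. This solves the problem of optimal rank amplification in every characteristic: an element of order $m$ can be placed at distance $1-\frac1m$ from the identity, for all elements simultaneously. We deduce that linear soficity over any given field is preserved by amalgamated products and HNN extensions over amenable subgroups, and by graph products.
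\end{abstract}

\subjclass[2020]{20F69, 20C07, 20E06, 16E50}
\keywords{Linear sofic group, rank metric, continuous ring, amplification, Rokhlin lemma, amenable group, graph of groups}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns groups that can be approximated by invertible matrices in the rank metric. Let $K$ be a field. The metric ultraproduct of a sequence of matrix algebras over $K$, taken with respect to the normalized ranks, is a continuous ring in the sense of von Neumann and carries a rank function $\rk$. We call it a \emph{rank ultraproduct} over $K$. Elek and Szab\'o~\cite{ElekSzabo04} used such rings to prove Kaplansky's direct finiteness conjecture for sofic groups. Following Arzhantseva and P\u{a}unescu~\cite{ArzhantsevaPaunescu}, a countable group is called \emph{linear sofic over $K$} if it embeds into the unit group $\GL(R)$ of some rank ultraproduct $R$ over $K$. Sofic groups are linear sofic over every field.

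An embedding $\pi\colon G\to\GL(R)$ may send non-trivial elements arbitrarily close to the identity. The \emph{amplification problem} asks how large the numbers $\rk(1-\pi(g))$ can be made by changing $\pi$. For permutations with the Hamming metric, Cartesian powers push all distances to $1$~\cite{ElekSzabo05}. The rank metric is harder to handle, since the rank of $1-a$ does not determine that of $1-a\otimes a$. By following Jordan normal forms through iterated tensor products, Arzhantseva and P\u{a}unescu~\cite{ArzhantsevaPaunescu} obtained the uniform lower bound $\frac14$ for $K=\C$. Stolz~\cite{Stolz} extended several results on complex linear sofic groups to arbitrary fields. Answering a question of Arzhantseva, Mallahi-Karai and Mohammadi Yekta~\cite{MallahiKaraiYekta} then determined the optimal bounds over $\C$: they are $\frac12$ in general and $1$ for torsion-free groups. To the best of our knowledge, the optimal bounds were not known over any field of positive characteristic.

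We obtain them, over every field, from the following structure theorem.

\begin{thm}[Theorem~\ref{theorem:rokhlin}]\label{theorem:rokhlin.introduction}
Let $G$ be a countable group that is linear sofic over a field $K$. There exist a rank ultraproduct $R$ over $K$ and a homomorphism $\pi\colon G\to\GL(R)$ such that, for every non-empty finite subset $F\subseteq G$, some principal right ideal $I$ of $R$ satisfies
\[
	R \,=\, \bigoplus\nolimits_{g\in F}\pi(g)I .
\]
\end{thm}

We say that such a homomorphism has the \emph{Rokhlin property}. In contrast to the Rokhlin lemma of Ornstein and Weiss~\cite{OrnsteinWeiss}, the theorem requires neither that $G$ be amenable nor that $F$ be a tile. For instance, it applies to $\{0,1,3\}\subseteq\Z$. For powers of a single element of a continuous ring, independent families of translates go back to von Neumann and Halperin~\cite{Halperin}, and were formalized by Bernard and Schneider~\cite[Definition~7.1]{BernardSchneider}. Bachner~\cite{Bachner} has constructed linear tilings for approximations of amenable algebras without zero divisors.

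The proof of Theorem~\ref{theorem:rokhlin.introduction} uses tensor powers, as does~\cite{ArzhantsevaPaunescu}, but no normal forms. Its main point is that the proportion of a space which cannot be covered by independent $F$-translates of a subspace is submultiplicative under tensor products (Proposition~\ref{proposition:submultiplicative}).

In the next statement, $\pi$ is extended linearly to the group algebra $K[G]$, and $\frac1\infty\defeq0$.

\begin{cor}\label{corollary:amplification}
Let $G$ be a countable group that is linear sofic over a field $K$. There exist a rank ultraproduct $R$ over $K$ and a homomorphism $\pi\colon G\to\GL(R)$ with the following properties.
\begin{enumerate}
	\item\label{corollary:amplification.order} $\rk(1-\pi(g))=1-\frac{1}{\ord(g)}$ for every $g\in G$.
	\item\label{corollary:amplification.support} $\rk(\pi(a))\geq\frac{1}{\lvert\supp a\rvert}$ for every $a\in K[G]\setminus\{0\}$.
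\end{enumerate}
In particular, $K[G]$ is stably finite.
\end{cor}

For $K=\C$, the existence of an embedding of $K[G]$ into a rank ultraproduct is due to~\cite{ArzhantsevaPaunescu}. Part~\ref{corollary:amplification.order} settles the amplification problem.

\begin{cor}\label{corollary:optimal}
Let $K$ be any field. The largest $\kappa$ such that every countable group $G$ that is linear sofic over $K$ admits a homomorphism $\pi$ into the unit group of a rank ultraproduct over $K$ with
\[
	\forall g\in G\setminus\{1\}\colon\qquad \rk(1-\pi(g))\geq\kappa
\]
is $\kappa=\frac12$. For torsion-free groups, it is $\kappa=1$.
\end{cor}

The Rokhlin property passes to subgroups, and on an amenable subgroup it determines the homomorphism up to conjugacy (Theorem~\ref{theorem:uniqueness}). This allows us to glue approximations of different groups. Soficity is preserved by amalgamation over amenable subgroups, as shown by Elek and Szab\'o~\cite{ElekSzabo11} and P\u{a}unescu~\cite{Paunescu} after work of Collins and Dykema~\cite{CollinsDykema}, and by graph products, as shown by Ciobanu, Holt and Rees~\cite{CiobanuHoltRees}. For linear sofic groups, Stolz~\cite{Stolz} proved closure under free products. Our second main result extends his theorem to both constructions.

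\begin{thm}[Theorems~\ref{theorem:trees} and~\ref{theorem:graph.products}]
Let $K$ be a field.
\begin{enumerate}
	\item Let a countable group $G$ act on a tree without inversions. If all edge stabilizers are amenable and all vertex stabilizers are linear sofic over $K$, then $G$ is linear sofic over $K$.
	\item Every graph product of countably many countable groups that are linear sofic over $K$ is linear sofic over $K$.
\end{enumerate}
\end{thm}

The paper proceeds as follows. Section~\ref{section:ultraproducts} collects what we need about rank ultraproducts. Section~\ref{section:independence} studies independent subspaces in tensor products, and Section~\ref{section:rokhlin} derives the Rokhlin property. Its consequences for amenable subgroups are the subject of Section~\ref{section:amenable}, and are applied to actions on trees in Section~\ref{section:trees}. Corollaries~\ref{corollary:amplification} and~\ref{corollary:optimal} are proved in Section~\ref{section:corollaries}.

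\section{Rank ultraproducts}\label{section:ultraproducts}

This section fixes notation and records some standard facts. Throughout, $K$ is a field and $\N=\{1,2,\ldots\}$. For a non-zero finite-dimensional vector space $V$ and $a\in\End(V)$, put $\rk(a)\defeq\dim(aV)/\dim V$.

Let $(V_n)_{n\in\N}$ be a sequence of non-zero finite-dimensional $K$-vector spaces, and let $\mathcal U$ be a non-principal ultrafilter on $\N$. The associated \emph{rank ultraproduct} is the unital $K$-algebra
\[
	R \,\defeq\, \Bigl(\prod\nolimits_{n}\End(V_n)\Bigr)\Big/\bigl\{(a_n)_n \bigm| \lim\nolimits_{n\to\mathcal U}\rk(a_n)=0\bigr\}.
\]
It is a von Neumann regular ring, with rank function $\rk(a)\defeq\lim_{n\to\mathcal U}\rk(a_n)$. Its principal right ideals form a complemented modular lattice $\lat(R)$ under sum and intersection. The function $\delta(aR)\defeq\rk(a)$ is well defined and strictly monotone on $\lat(R)$, and
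\[
	\delta(I+J)+\delta(I\cap J)=\delta(I)+\delta(J),\qquad \delta(\{x\in R\mid ax=0\})=1-\rk(a)
\]
for all $I,J\in\lat(R)$ and $a\in R$; see, e.g.,~\cite[Sections~3 and~4]{BernardSchneider}.

\begin{remark}\label{remark:ultraproduct}
Let $R$ be as above.
\begin{enumerate}
	\item\label{remark:units} Every $a_n\in\End(V_n)$ is at rank distance $1-\rk(a_n)$ from an invertible map. Hence $a\in R$ is a unit if and only if $\rk(a)=1$, and every unit is represented by a sequence of invertible maps. In particular, $ab=1$ implies $ba=1$ in $R$.
	\item\label{remark:matrices} For $k\in\N$, the ring $\M_k(R)$ is the rank ultraproduct associated with $(V_n^k)_n$.
	\item\label{remark:subspaces} For subspaces $W_n\leq V_n$, let $[W_n]$ be the set of elements of $R$ having a representative $(x_n)_n$ with $x_nV_n\subseteq W_n$ for all $n$. Then $aR=[a_nV_n]$, so these sets are precisely the principal right ideals. Moreover,
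	\begin{gather*}
		[W_n]+[W'_n]=[W_n+W'_n],\qquad a[W_n]=[a_nW_n],\\
		\delta([W_n])=\lim\nolimits_{n\to\mathcal U}\dim W_n/\dim V_n.
	\end{gather*}
	\item\label{remark:isomorphic} If $I,J\in\lat(R)$ and $\delta(I)=\delta(J)$, then $I\cong J$ as right $R$-modules. Indeed, shrinking the larger of the two representing subspaces for each $n$, we may assume that they have equal dimensions. Then some unit carries $I$ onto $J$.
	\item\label{remark:direct} If $I_1,\ldots,I_k\in\lat(R)$ and $\delta(\sum_iI_i)=\sum_i\delta(I_i)$, then the sum is direct.
	\item\label{remark:bounds} Let $a\in R$ and $I\in\lat(R)$. If left multiplication by $a$ is injective on $I$, then $\rk(a)\geq\delta(I)$. If $aI=\{0\}$, then $\rk(a)\leq1-\delta(I)$.
\end{enumerate}
\end{remark}

We also need an instance of countable saturation.

\begin{lem}\label{lemma:saturation}
Let $R$ be a rank ultraproduct. For each $k\in\N$, let $a_k,b_k\in R$ and let $C_k\subseteq[0,1]$ be closed. Suppose that for every $m\in\N$ there is $x^{(m)}\in R$ with
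\[
	\forall k\leq m\colon\qquad \operatorname{dist}\bigl(\rk(a_kx^{(m)}-x^{(m)}b_k),C_k\bigr)<\tfrac1m .
\]
Then there is $x\in R$ with $\rk(a_kx-xb_k)\in C_k$ for all $k\in\N$.
\end{lem}

\begin{proof}
Fix representatives of all elements involved. Let $A_m\in\mathcal U$ be the set of those $n\geq m$ for which the $m$ displayed inequalities hold in the $n$-th coordinate. For $n\in\bigcup_mA_m$, let $m(n)$ be the largest $m$ with $n\in A_m$, and put $x_n\defeq x_n^{(m(n))}$. For all other $n$, put $x_n\defeq0$. Since $m(n)\geq m$ on $A_m$, the sequence $(x_n)_n$ represents an element as required.
\end{proof}

\begin{definition}
A \emph{rank representation} of a countable group $G$ is a homomorphism $\pi\colon G\to\GL(R)$, where $R$ is a rank ultraproduct over $K$. We write $\Res_K(G)$ for the intersection of the kernels of all rank representations of $G$.
\end{definition}

Thus $G$ is linear sofic over $K$ if and only if it has an injective rank representation. Note that $\Res_K(G)$ is normal in $G$ and that $\Res_K(G/\Res_K(G))=\{1\}$.

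\section{Independent subspaces}\label{section:independence}

This section contains the finite-dimensional part of the argument. Let $G$ be a group. A \emph{model} of $G$ over a field $L$ is any map $\phi\colon G\to\GL(V)$, where $V$ is a non-zero finite-dimensional $L$-vector space. Its \emph{defect} on a non-empty finite set $E\subseteq G$ is
\[
	\df_E(\phi)\,\defeq\,\max\nolimits_{g,h\in E}\rk(\phi(gh)-\phi(g)\phi(h)).
\]
Direct sums and tensor products of models are formed pointwise. We let $\phi^+$ denote the model $g\mapsto\phi(g)\oplus\mathrm{id}_V$ on $V\oplus V$. Since $a\otimes b-a'\otimes b'=(a-a')\otimes b+a'\otimes(b-b')$, we have
\begin{equation}\label{eq:defect}
	\df_E(\phi\otimes\psi)\leq\df_E(\phi)+\df_E(\psi),\qquad \df_E(\phi^+)\leq\df_E(\phi).
\end{equation}

\begin{definition}
Let $\phi\colon G\to\GL(V)$ be a model and let $F\subseteq G$ be finite and non-empty. A subspace $W\leq V$ is \emph{$(\phi,F)$-independent} if the map
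\[
	W^F\longrightarrow V,\qquad (w_g)_{g\in F}\longmapsto\sum\nolimits_{g\in F}\phi(g)w_g
\]
is injective. We put
\[
	\cov_F(\phi)\,\defeq\,\max\left\{\frac{|F|\dim W}{\dim V}\;\middle|\; W\text{ is $(\phi,F)$-independent}\right\}\,\in\,[0,1].
\]
\end{definition}

We first produce independent subspaces for pairs, and then for arbitrary finite sets.

\begin{lem}\label{lemma:pair}
Let $\phi\colon G\to\GL(V)$ be a model and let $g,h\in G$ be distinct. There is a $(\phi^+,\{g,h\})$-independent subspace of dimension $\rk(\phi(g)-\phi(h))\dim V$.
\end{lem}

\begin{proof}
Let $W_0$ be a complement of $\ker(\phi(g)-\phi(h))$ in $V$, and let $W\defeq\{(w,w)\mid w\in W_0\}$. Suppose that $w,w'\in W_0$ satisfy
\[
	(\phi(g)w,w)+(\phi(h)w',w')=0 .
\]
Then $w'=-w$ and $(\phi(g)-\phi(h))w=0$, so $w=w'=0$.
\end{proof}

\begin{lem}\label{lemma:pairs}
Let $E\subseteq G$ be finite with $|E|\geq2$, and let $P$ be the set of two-element subsets of $E$. For each $p\in P$, let $\phi_p\colon G\to\GL(V_p)$ be a model over a field $L$, and let $W_p\leq V_p$ be $(\phi_p,p)$-independent. Put $\phi\defeq\bigotimes_{p\in P}\phi_p$. Then $W\defeq\bigotimes_{p\in P}W_p$ is $(\phi,E)$-independent.
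\end{lem}

\begin{proof}
Fix $g\in E$. If $p=\{g,h\}$, let $q_p$ be the quotient map $V_p\to V_p/\phi_p(h)W_p$. If $g\notin p$, let $q_p$ be the identity of $V_p$. Each $q_p$ is injective on $\phi_p(g)W_p$, so $q\defeq\bigotimes_pq_p$ is injective on $\phi(g)W$. On the other hand, $q$ vanishes on $\phi(h)W$ for each $h\in E\setminus\{g\}$, because of the factor indexed by $\{g,h\}$. Applying $q$ to a relation $\sum_{h\in E}\phi(h)w_h=0$ with $w_h\in W$ therefore gives $w_g=0$.
\end{proof}

The subspaces found so far may cover only a small proportion of the space. The next result improves that proportion.

\begin{prop}\label{proposition:submultiplicative}
Let $F\subseteq G$ be finite and non-empty, and let $\phi\colon G\to\GL(V)$ and $\psi\colon G\to\GL(V')$ be models over a field $L$ with $|L|\geq|F|$. Then
\[
	1-\cov_F(\phi\otimes\psi)\,\leq\,(1-\cov_F(\phi))(1-\cov_F(\psi)).
\]
\end{prop}

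\begin{proof}
Let $W\leq V$ and $W'\leq V'$ be independent subspaces attaining $c\defeq\cov_F(\phi)$ and $c'\defeq\cov_F(\psi)$, respectively. Put
\[
	U\defeq\bigoplus\nolimits_{g\in F}\phi(g)W,\qquad U_g\defeq\phi(g)^{-1}U\quad(g\in F).
\]
Each $U_g$ contains $W$ and has dimension $c\dim V$.

The subspaces $U_g$ have a common complement. To see this, let $Y\leq V$ be maximal subject to $Y\cap U_g=\{0\}$ for all $g\in F$. The subspaces $U_g+Y$ all have the same dimension, and by maximality their union is $V$. A vector space over $L$ is not the union of $|F|$ proper subspaces, since $|L|\geq|F|$. Hence $V=U_g\oplus Y$ for all $g\in F$. In particular, $\dim Y=(1-c)\dim V$ and $W\cap Y=\{0\}$.

We claim that
\[
	Z\,\defeq\,(W\otimes V')\oplus(Y\otimes W')
\]
is $(\phi\otimes\psi,F)$-independent. Suppose that
\begin{equation}\label{eq:relation}
	\sum\nolimits_{g\in F}(\phi(g)\otimes\psi(g))(x_g+y_g)=0,
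\end{equation}
where $x_g\in W\otimes V'$ and $y_g\in Y\otimes W'$. Let $q\colon V\to V/U$ be the quotient map. Applying $q\otimes\mathrm{id}$ to~\eqref{eq:relation} removes the terms involving $x_g$ and leaves
\[
	\sum\nolimits_{g\in F}(q\phi(g)\otimes\psi(g))y_g=0.
\]
The summand indexed by $g$ lies in $(V/U)\otimes\psi(g)W'$. The sum of these subspaces is direct by the choice of $W'$, so every summand vanishes. Since $q\phi(g)$ is injective on $Y$, it follows that $y_g=0$ for all $g\in F$. The remaining summands in~\eqref{eq:relation} lie in the subspaces $\phi(g)W\otimes V'$, whose sum is direct by the choice of $W$. Thus $x_g=0$ for all $g\in F$, which proves the claim. Consequently,
\[
	\cov_F(\phi\otimes\psi)\,\geq\,\frac{|F|\dim Z}{\dim V\dim V'}\,=\,c+(1-c)c'. \qedhere
\]
\end{proof}

\section{Rokhlin property}\label{section:rokhlin}

We now prove Theorem~\ref{theorem:rokhlin.introduction}. For later use we work under the formally weaker hypothesis $\Res_K(G)=\{1\}$, and we treat countably many groups at once.

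\begin{definition}
A rank representation $\pi\colon G\to\GL(R)$ has the \emph{Rokhlin property} if, for every non-empty finite $F\subseteq G$, there is $I\in\lat(R)$ with $R=\bigoplus_{g\in F}\pi(g)I$.
\end{definition}

\begin{remark}\label{remark:rokhlin}
In this situation $\delta(I)=1/|F|$. Taking $|F|=2$ shows that $\pi$ is injective. The Rokhlin property is preserved by conjugation with a unit of $R$, and by precomposition with an injective homomorphism.
\end{remark}

\begin{prop}\label{proposition:finitary}
Let $G$ be a countable group with $\Res_K(G)=\{1\}$. For every non-empty finite $E\subseteq G$ and every $\epsilon>0$, there is a model $\psi$ of $G$ over $K$ such that $\df_E(\psi)\leq\epsilon$ and $\cov_F(\psi)\geq1-\epsilon$ for all non-empty $F\subseteq E$.
\end{prop}

\begin{proof}
If $|E|=1$, the trivial representation suffices. Otherwise, let $P$ be the set of two-element subsets of $E$. For each $p=\{g,h\}\in P$, choose a rank representation $\pi_p$ and a number $r_p$ with
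\[
	0<r_p<\rk(\pi_p(g)-\pi_p(h)).
\]
Put $c\defeq\prod_{p\in P}(r_p/2)$ and choose $m\in\N$ with $(1-c)^m\leq\epsilon$. Represent the values of $\pi_p$ by sequences of invertible maps, using Remark~\ref{remark:ultraproduct}\ref{remark:units}. A suitable coordinate then gives a model $\phi_p$ over $K$ with
\[
	\df_E(\phi_p)\leq\frac{\epsilon}{m|P|},\qquad \rk(\phi_p(g)-\phi_p(h))\geq r_p .
\]

Let $L$ be a finite extension of $K$ with $|L|\geq|E|$, where we take $L=K$ if $K$ is infinite. Extend scalars to $L$, which changes no ranks, and form the models
\[
	\phi\defeq\bigotimes\nolimits_{p\in P}\phi_p^+,\qquad \psi\defeq\phi^{\otimes m}
\]
over $L$. By~\eqref{eq:defect}, $\df_E(\psi)\leq\epsilon$. By Lemmas~\ref{lemma:pair} and~\ref{lemma:pairs}, the space $V$ of $\phi$ contains a $(\phi,E)$-independent subspace of dimension at least $c\dim V$. This subspace is $(\phi,F)$-independent for every non-empty $F\subseteq E$, so $\cov_F(\phi)\geq c$. Proposition~\ref{proposition:submultiplicative} now gives
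\[
	1-\cov_F(\psi)\,\leq\,(1-c)^m\,\leq\,\epsilon .
\]
Finally, regard $\psi$ as a model over $K$. Restriction of scalars multiplies all dimensions by $[L:K]$ and preserves independence, so both estimates remain valid.
\end{proof}

\begin{thm}\label{theorem:rokhlin}
Let $(G_i)_{i\in\N}$ be countable groups with $\Res_K(G_i)=\{1\}$ for all $i$. There is a rank ultraproduct $R$ over $K$ such that each $G_i$ has a rank representation $\pi_i\colon G_i\to\GL(R)$ with the Rokhlin property. In particular, a countable group $G$ is linear sofic over $K$ if and only if $\Res_K(G)=\{1\}$.
\end{thm}

\begin{proof}
Write $G_i$ as an increasing union of non-empty finite sets $E_{i,n}$, $n\in\N$. For $i\leq n$, let $\psi_{i,n}$ be a model of $G_i$ given by Proposition~\ref{proposition:finitary} for $E_{i,n}$ and $\epsilon=\frac1n$. Replacing a model by a direct sum of copies of itself preserves its defect and does not decrease $\cov_F$. We may therefore assume that $\psi_{1,n},\ldots,\psi_{n,n}$ act on the same space $V_n$. For $i>n$, let $\psi_{i,n}$ be the trivial representation on $V_n$.

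Let $R$ be a rank ultraproduct associated with $(V_n)_n$, and let $\pi_i(g)$ be the class of $(\psi_{i,n}(g))_n$. The defects tend to zero, so $\pi_i\colon G_i\to\GL(R)$ is a homomorphism. Given a non-empty finite $F\subseteq G_i$, choose $(\psi_{i,n},F)$-independent subspaces $W_n$ with $|F|\dim W_n/\dim V_n\to1$, and put $I\defeq[W_n]$. By Remark~\ref{remark:ultraproduct}\ref{remark:subspaces},
\[
	\delta\Bigl(\sum\nolimits_{g\in F}\pi_i(g)I\Bigr)\,=\,1\,=\,\sum\nolimits_{g\in F}\delta(\pi_i(g)I).
\]
Hence the sum equals $R$, and it is direct by Remark~\ref{remark:ultraproduct}\ref{remark:direct}. The last assertion follows from Remark~\ref{remark:rokhlin}.
\end{proof}

The Rokhlin property has the following numerical consequences.

\begin{prop}\label{proposition:ranks}
Let $\pi\colon G\to\GL(R)$ have the Rokhlin property.
\begin{enumerate}
	\item\label{proposition:ranks.support} $\rk(\pi(a))\geq1/\lvert\supp a\rvert$ for all $a\in K[G]\setminus\{0\}$. In particular, the elements $\pi(g)$, $g\in G$, are linearly independent over $K$.
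	\item\label{proposition:ranks.order} $\rk(1-\pi(g))=1-1/\ord(g)$ for all $g\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
\ref{proposition:ranks.support} Let $F\defeq\supp a$ and write $R=\bigoplus_{g\in F}\pi(g)I$. Left multiplication by $\pi(a)$ is injective on $I$. So $\rk(\pi(a))\geq\delta(I)=1/|F|$ by Remark~\ref{remark:ultraproduct}\ref{remark:bounds}.

\ref{proposition:ranks.order} We may assume that $g\neq1$. Let $m$ be an integer with $2\leq m\leq\ord(g)$, and write $R=\bigoplus_{i=0}^{m-1}\pi(g^i)I$. Suppose that $x_0,\ldots,x_{m-2}\in I$ satisfy
\[
	(1-\pi(g))\sum\nolimits_{i=0}^{m-2}\pi(g^i)x_i=0 .
\]
Comparing components gives $x_0=0$ and $x_i=x_{i-1}$ for $1\leq i\leq m-2$. Thus $1-\pi(g)$ is injective on $\bigoplus_{i=0}^{m-2}\pi(g^i)I$, and so $\rk(1-\pi(g))\geq1-\frac1m$. This proves the claim if $g$ has infinite order.

If $m=\ord(g)$ is finite, put $s\defeq\sum_{i=0}^{m-1}\pi(g^i)$. Then $1-\pi(g)$ annihilates $sR$, and $\delta(sR)\geq\frac1m$ by~\ref{proposition:ranks.support}. Remark~\ref{remark:ultraproduct}\ref{remark:bounds} gives the reverse inequality.
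\end{proof}

\section{Amenable subgroups}\label{section:amenable}

In this section we apply the Rokhlin property to F\o lner sets. Recall that a countable group $H$ is amenable if and only if it has a \emph{F\o lner sequence}, that is, a sequence of non-empty finite subsets $T_m$ with $|hT_m\setminus T_m|/|T_m|\to0$ for every $h\in H$. Both results below rest on the same construction of approximate intertwiners.

\begin{lem}\label{lemma:intertwiner}
Let $\pi,\sigma\colon H\to\GL(R)$ be rank representations. Let $T\subseteq H$ be finite and $J\in\lat(R)$ be such that $R=\bigoplus_{t\in T}\pi(t)J$. For every homomorphism $\theta\colon J\to R$ of right $R$-modules, there is $x\in R$ such that $xR=\sum_{t\in T}\sigma(t)\theta(J)$ and
\[
	\forall h\in H\colon\qquad \rk(\sigma(h)x-x\pi(h))\,\leq\,\frac{|hT\setminus T|}{|T|}.
\]
\end{lem}

\begin{proof}
The rule $\pi(t)y\mapsto\sigma(t)\theta(y)$, for $t\in T$ and $y\in J$, defines an endomorphism of the right module $R$. It is left multiplication by some $x\in R$, and its image is as stated. If both $t$ and $ht$ belong to $T$, then
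\[
	x\pi(h)\pi(t)y\,=\,\sigma(ht)\theta(y)\,=\,\sigma(h)x\pi(t)y
\]
for all $y\in J$. So $\sigma(h)x-x\pi(h)$ annihilates all but at most $|hT\setminus T|$ of the summands $\pi(t)J$. Each summand has dimension $1/|T|$, and Remark~\ref{remark:ultraproduct}\ref{remark:bounds} applies.
\end{proof}

The next theorem is a linear counterpart of the uniqueness theorem of Elek and Szab\'o for sofic approximations of amenable groups~\cite{ElekSzabo11}. For amenable algebras without zero divisors, see~\cite{Bachner}.

\begin{thm}\label{theorem:uniqueness}
Let $H$ be a countable amenable group, and let $\pi,\sigma\colon H\to\GL(R)$ have the Rokhlin property. Then there is $u\in\GL(R)$ with $u\pi(h)u^{-1}=\sigma(h)$ for all $h\in H$.
\end{thm}

\begin{proof}
For a non-empty finite $T\subseteq H$, write
\[
	R=\bigoplus\nolimits_{t\in T}\pi(t)J=\bigoplus\nolimits_{t\in T}\sigma(t)J'.
\]
Since $\delta(J)=\delta(J')$, Remark~\ref{remark:ultraproduct}\ref{remark:isomorphic} provides an isomorphism $\theta\colon J\to J'$. The corresponding element $x$ from Lemma~\ref{lemma:intertwiner} satisfies $xR=R$, that is, $\rk(x)=1$. Let $T$ run through a F\o lner sequence and apply Lemma~\ref{lemma:saturation}. We obtain $u\in R$ with $\rk(u)=1$ and $\sigma(h)u=u\pi(h)$ for all $h\in H$. By Remark~\ref{remark:ultraproduct}\ref{remark:units}, $u$ is a unit.
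\end{proof}

\begin{prop}\label{proposition:commutant}
Let $\pi\colon G\to\GL(R)$ have the Rokhlin property, let $H\leq G$ be amenable, and let $g\in G\setminus H$. Then some element of $R$ commutes with every element of $\pi(H)$, but not with $\pi(g)$.
\end{prop}

\begin{proof}
Let $T\subseteq H$ be finite and non-empty. Since $g\notin H$, the sets $T$ and $gT$ are disjoint. Write
\[
	R=\bigoplus\nolimits_{f\in T\cup gT}\pi(f)I=\bigoplus\nolimits_{t\in T}\pi(t)J,
\]
and put $A\defeq\bigoplus_{t\in T}\pi(t)I$. Then $R=A\oplus\pi(g)A$ and $\delta(A)=\frac12$. As $\delta(J)=2\delta(I)$, the module $J$ is isomorphic to the sum of two of the summands $\pi(f)I$, and so there is a surjective homomorphism $\theta\colon J\to I$. Lemma~\ref{lemma:intertwiner}, with both representations equal to $\pi|_H$, gives $x\in R$ with $xR=A$ and
\[
	\forall h\in H\colon\qquad \rk(\pi(h)x-x\pi(h))\leq|hT\setminus T|/|T|.
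\]
Let $e\in R$ be the idempotent that projects onto $\pi(g)A$ along $A$. Then $ex=0$ and $e\pi(g)x=\pi(g)x$, whence
\[
	\rk(\pi(g)x-x\pi(g))\,\geq\,\rk\bigl(e(\pi(g)x-x\pi(g))\bigr)\,=\,\rk(\pi(g)x)\,=\,\tfrac12 .
\]
This bound does not depend on $T$. Letting $T$ run through a F\o lner sequence of $H$, we conclude by Lemma~\ref{lemma:saturation}.
\end{proof}

\section{Actions on trees}\label{section:trees}

Theorem~\ref{theorem:uniqueness} will give a rank representation of an amalgam that is injective on the factors. This section shows how to pass from there to the whole group. The following property of the edge groups is what we need.

\begin{definition}
A subgroup $H$ of a countable group $G$ is \emph{rank separable} if, for every $g\in G\setminus H\Res_K(G)$, there exist a rank representation $\pi\colon G\to\GL(R)$ and an element of $R$ that commutes with every element of $\pi(H)$, but not with $\pi(g)$.
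\end{definition}

\begin{lem}\label{lemma:separable}
Amenable subgroups and retracts of a countable group $G$ are rank separable.
\end{lem}

\begin{proof}
Put $N\defeq\Res_K(G)$, and let $H\leq G$ and $g\in G\setminus HN$.

Suppose that $H$ is amenable. By Theorem~\ref{theorem:rokhlin}, $G/N$ has a rank representation with the Rokhlin property. Apply Proposition~\ref{proposition:commutant} to the amenable subgroup $HN/N$ and the element $gN$.

Suppose instead that $r\colon G\to H$ is a retraction. Then $r(g)^{-1}g\notin N$, so $\pi(g)\neq\pi(r(g))$ for some rank representation $\pi\colon G\to\GL(R)$. Consider the rank representation $f\mapsto\diag(\pi(f),\pi(r(f)))$ in $\M_2(R)$. The matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ commutes with the image of $f$ if and only if $\pi(f)=\pi(r(f))$. This holds for $f\in H$ and fails for $f=g$.
\end{proof}

The triangular matrices in the next proof are a version of the Magnus embedding~\cite{Magnus}. For Bass--Serre theory we refer to~\cite{Serre}.

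\begin{prop}\label{proposition:tree}
Let a countable group $G$ act on a tree $X$ without inversions. Suppose that every edge stabilizer is rank separable in $G$, and that $\Res_K(G)$ intersects every vertex stabilizer trivially. Then $G$ is linear sofic over $K$.
\end{prop}

\begin{proof}
By Theorem~\ref{theorem:rokhlin}, it suffices to show that $N\defeq\Res_K(G)$ is trivial. Suppose that it is not. The group $N$ acts freely on $X$, so it is the fundamental group of the graph $N\backslash X$. Hence this graph contains a closed path of positive length without repeated edges. Lifting it, we obtain a path $\gamma$ in $X$ from a vertex $v$ to $wv$, for some $w\in N$, whose edges lie in pairwise distinct $N$-orbits.

Let $e$ be an edge of $\gamma$ and let $H$ be its stabilizer. List the edges of $\gamma$ in the $G$-orbit of $e$ as $g_1e,\ldots,g_ke$, where $k\geq1$. Since $N$ is normal,
\begin{equation}\label{eq:cosets}
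	g_j^{-1}g_i\notin HN\qquad(i\neq j).
\end{equation}
Consider the countable group
\[
	D\,\defeq\,\langle\, G,z\mid zh=hz\ \text{ for all }h\in H\,\rangle .
\]
Let $i\neq j$. By~\eqref{eq:cosets} and rank separability, there are a rank representation $\rho\colon G\to\GL(S)$ and $c\in S$ commuting with $\rho(H)$ but not with $\rho(g_j^{-1}g_i)$. The assignment
\[
	g\longmapsto\begin{pmatrix}\rho(g)&0\\0&\rho(g)\end{pmatrix},\qquad z\longmapsto\begin{pmatrix}1&c\\0&1\end{pmatrix}
\]
is a rank representation of $D$ that distinguishes $g_izg_i^{-1}$ from $g_jzg_j^{-1}$. So the $k$ elements $g_izg_i^{-1}$ are pairwise distinct modulo $\Res_K(D)$. Apply Theorem~\ref{theorem:rokhlin} and Proposition~\ref{proposition:ranks}\ref{proposition:ranks.support} to $D/\Res_K(D)$. This gives a rank representation $\pi\colon D\to\GL(R)$ such that
\begin{equation}\label{eq:independent}
	\pi(g_1zg_1^{-1}),\ \ldots,\ \pi(g_kzg_k^{-1})\ \text{ are linearly independent over $K$.}
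\end{equation}

Fix a $G$-invariant orientation of $X$. Label the edge $ge$ by $\pi(gzg^{-1})$ for $g\in G$, and label all edges outside $Ge$ by $0$. This is well defined, because $z$ commutes with $H$. For vertices $x,y$, let $s(x,y)\in R$ be the sum of the labels along a path from $x$ to $y$, with signs given by the orientation. Since $X$ is a tree, the sum does not depend on the path. Thus
\[
	s(x,y)+s(y,y')=s(x,y'),\qquad s(gx,gy)=\pi(g)s(x,y)\pi(g)^{-1}
\]
for all vertices $x,y,y'$ and all $g\in G$. It follows that $b(g)\defeq s(v,gv)$ satisfies
\[
	b(gh)=b(g)+\pi(g)b(h)\pi(g)^{-1}\qquad(g,h\in G).
\]
Therefore
\[
	\tau\colon G\longrightarrow\GL(\M_2(R)),\qquad g\longmapsto\begin{pmatrix}\pi(g)&b(g)\pi(g)\\0&\pi(g)\end{pmatrix}
\]
is a rank representation. Computing along $\gamma$, we find
\[
	b(w)\,=\,\sum\nolimits_{i=1}^k\pm\,\pi(g_izg_i^{-1})\,\stackrel{\eqref{eq:independent}}{\neq}\,0 .
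\]
Hence $\tau(w)\neq1$, which contradicts $w\in\Res_K(G)$.
\end{proof}

We can now prove the two permanence results.

\begin{thm}\label{theorem:trees}
Let a countable group $G$ act on a tree without inversions. If all edge stabilizers are amenable and all vertex stabilizers are linear sofic over $K$, then $G$ is linear sofic over $K$.
\end{thm}

\begin{proof}
Passing to the subtree spanned by one orbit of vertices, we may assume that the tree is countable. By~\cite[I.5.4]{Serre}, $G$ is the fundamental group of a countable connected graph of groups, whose vertex groups $G_v$ and edge groups $G_e$ are isomorphic to the respective stabilizers. Orient the edges, let $\alpha_e\colon G_e\to G_{o(e)}$ and $\beta_e\colon G_e\to G_{t(e)}$ be the edge embeddings, and fix a maximal subtree $Y$. Then $G$ is obtained from the free product of the groups $G_v$ and the free group on letters $s_e$ by imposing the relations
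\[
	s_e\alpha_e(h)s_e^{-1}=\beta_e(h)\quad(h\in G_e),\qquad s_e=1\quad(e\in Y).
\]

By Theorem~\ref{theorem:rokhlin}, there are a single rank ultraproduct $R$ and rank representations $\pi_v\colon G_v\to\GL(R)$ with the Rokhlin property. For each edge $e$, the representations $\pi_{o(e)}\circ\alpha_e$ and $\pi_{t(e)}\circ\beta_e$ of $G_e$ have the Rokhlin property, so they are conjugate by Theorem~\ref{theorem:uniqueness}. Choose a root of $Y$. Proceeding by induction on the distance from the root, replace each $\pi_v$ by a conjugate so that
\[
	\pi_{o(e)}\circ\alpha_e=\pi_{t(e)}\circ\beta_e\qquad(e\in Y).
\]
For $e\notin Y$, send $s_e$ to a unit conjugating $\pi_{o(e)}\circ\alpha_e$ to $\pi_{t(e)}\circ\beta_e$. This defines a rank representation of $G$ that is injective on each $G_v$.

Every vertex stabilizer is conjugate to some $G_v$, and hence intersects the normal subgroup $\Res_K(G)$ trivially. The edge stabilizers are rank separable by Lemma~\ref{lemma:separable}. So Proposition~\ref{proposition:tree} applies.
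\end{proof}

Given a simple graph with vertex set $S$ and groups $(G_v)_{v\in S}$, their \emph{graph product} $G_S$ is the quotient of the free product of the $G_v$ by the relations that make $G_v$ and $G_w$ commute whenever $v$ and $w$ are adjacent. For $S'\subseteq S$, the graph product $G_{S'}$ over the induced subgraph is a retract of $G_S$.

\begin{thm}\label{theorem:graph.products}
Let $S$ be the vertex set of a countable simple graph, and let $(G_v)_{v\in S}$ be countable groups that are linear sofic over $K$. Then $G_S$ is linear sofic over $K$.
\end{thm}

\begin{proof}
By Theorem~\ref{theorem:rokhlin}, we have to show that $\Res_K(G_S)=\{1\}$. Note that $\Res_K(G_S)$ intersects every linear sofic retract of $G_S$ trivially. Each element lies in $G_{S'}$ for some finite $S'\subseteq S$, so we may assume that $S$ is finite, and argue by induction on $|S|$.

If the graph is complete, then $G_S$ is a direct product, and the claim follows by projecting to the factors. Otherwise, choose a vertex $v$ that is not adjacent to all other vertices, and let $S_0$ be its set of neighbours. Comparing presentations shows that
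\[
	G_S\,=\,G_{S\setminus\{v\}}\ast_{G_{S_0}}G_{S_0\cup\{v\}}.
\]
Both factors are retracts of $G_S$, and both are linear sofic over $K$ by induction. Hence $\Res_K(G_S)$ intersects all vertex stabilizers of the Bass--Serre tree trivially. The edge stabilizers are conjugates of the retract $G_{S_0}$, so they are retracts themselves, and are rank separable by Lemma~\ref{lemma:separable}. Proposition~\ref{proposition:tree} completes the induction.
\end{proof}

\section{Proofs of corollaries}\label{section:corollaries}

\begin{proof}[Proof of Corollary~\ref{corollary:amplification}]
Both assertions follow from Theorem~\ref{theorem:rokhlin} and Proposition~\ref{proposition:ranks}. By~\ref{corollary:amplification.support}, $\M_k(K[G])$ embeds unitally into $\M_k(R)$ for each $k\in\N$. The latter ring is directly finite by Remark~\ref{remark:ultraproduct}\ref{remark:units} and~\ref{remark:matrices}, so $K[G]$ is stably finite.
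\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:optimal}]
By Corollary~\ref{corollary:amplification}\ref{corollary:amplification.order}, the bound $\frac12$ can always be achieved, and the bound $1$ can be achieved for torsion-free groups. It remains to see that $\frac12$ cannot be improved over any field. Over $\C$, this is shown in~\cite{MallahiKaraiYekta}.

Let $G\defeq\bigoplus_{\N}\Z/2\Z$. This group is residually finite, so $\Res_K(G)=\{1\}$, and $G$ is linear sofic over $K$. Let $\pi\colon G\to\GL(R)$ be any rank representation.

If $\cha K=2$, then $(1-\pi(g))^2=0$ for all $g\in G$. Remark~\ref{remark:ultraproduct}\ref{remark:bounds}, applied to $I=(1-\pi(g))R$, gives $\rk(1-\pi(g))\leq\frac12$.

Suppose that $\cha K\neq2$, and let $A\leq G$ be a non-trivial finite subgroup. The elements
\[
	e_\chi\defeq\frac1{|A|}\sum\nolimits_{g\in A}\chi(g)\pi(g),
\]
where $\chi$ runs through the homomorphisms $A\to\{\pm1\}$, are pairwise orthogonal idempotents with sum $1$. For $g\in A$ we have $1-\pi(g)=2\sum_{\chi(g)=-1}e_\chi$. Each $\chi$ takes the value $-1$ on at most half of $A$, so
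\[
	\sum\nolimits_{g\in A}\rk(1-\pi(g))\,=\,\sum\nolimits_\chi|\chi^{-1}(-1)|\rk(e_\chi)\,\leq\,\frac{|A|}2 .
\]
Hence some $g\in A\setminus\{1\}$ satisfies $\rk(1-\pi(g))\leq\frac{|A|}{2(|A|-1)}$. As $A$ can be arbitrarily large, it follows that $\inf_{g\neq1}\rk(1-\pi(g))\leq\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ArzhantsevaPaunescu}
G.~Arzhantseva and L.~P\u{a}unescu, \emph{Linear sofic groups and algebras}, Trans. Amer. Math. Soc. \textbf{369} (2017), 2285--2310.

\bibitem{Bachner}
B.~Bachner, \emph{Linear sofic representations of amenable algebras}, arXiv preprint.

\bibitem{BernardSchneider}
J.~Bernard and F.~M.~Schneider, \emph{Width bounds and Steinhaus property for unit groups of continuous rings}, arXiv preprint, 2024.

\bibitem{CiobanuHoltRees}
L.~Ciobanu, D.~F.~Holt and S.~Rees, \emph{Sofic groups: graph products and graphs of groups}, Pacific J. Math. \textbf{271} (2014), 53--64.

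\bibitem{CollinsDykema}
B.~Collins and K.~J.~Dykema, \emph{Free products of sofic groups with amalgamation over monotileably amenable groups}, M\"unster J. Math. \textbf{4} (2011), 101--118.

\bibitem{ElekSzabo04}
G.~Elek and E.~Szab\'o, \emph{Sofic groups and direct finiteness}, J. Algebra \textbf{280} (2004), 426--434.

\bibitem{ElekSzabo05}
G.~Elek and E.~Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. \textbf{332} (2005), 421--441.

\bibitem{ElekSzabo11}
G.~Elek and E.~Szab\'o, \emph{Sofic representations of amenable groups}, Proc. Amer. Math. Soc. \textbf{139} (2011), 4285--4291.

\bibitem{Halperin}
I.~Halperin, \emph{Transcendental elements in continuous rings}, Canad. J. Math. \textbf{14} (1962), 39--44.

\bibitem{Magnus}
W.~Magnus, \emph{On a theorem of Marshall Hall}, Ann. of Math. (2) \textbf{40} (1939), 764--768.

\bibitem{MallahiKaraiYekta}
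K.~Mallahi-Karai and M.~Mohammadi Yekta, \emph{Optimal linear sofic approximations of countable groups}, arXiv preprint, 2021.

\bibitem{OrnsteinWeiss}
D.~S.~Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. \textbf{48} (1987), 1--141.

\bibitem{Paunescu}
L.~P\u{a}unescu, \emph{On sofic actions and equivalence relations}, J. Funct. Anal. \textbf{261} (2011), 2461--2485.

\bibitem{Serre}
J.-P.~Serre, \emph{Trees}, Springer, Berlin, 1980.

\bibitem{Stolz}
A.~Stolz, \emph{Properties of linearly sofic groups}, arXiv preprint, 2013.

\end{thebibliography}

\end{document}
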